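# Finding rooted topological subgraphs of embedded digraphs is fixed-parameter tractable

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $G$ be a digraph of size $n$ and Euler genus at most $g$, and let $H$ be a loopless digraph of size $k$. We show that one can decide in time $f(k,g)\cdot n^{O(g+1)}$ whether $G$ contains a directed subdivision of $H$ with prescribed branch vertices. In particular, the directed disjoint paths problem is fixed-parameter tractable on every fixed surface. This was previously known for the plane. If the branch vertices are not prescribed, then the problem is W[1]-hard already for planar acyclic digraphs. We also show that strong immersion testing in undirected graphs is fixed-parameter tractable, as conjectured by Grohe, Kawarabayashi, Marx, and Wollan.

## 1 Introduction

Let $H$ and $G$ be digraphs, and let $\rho:V(H)\to V(G)$ be injective. The vertices $\rho(v)$ are called *roots*. We say that $H$ is a *rooted topological subgraph* of $G$ if the edges $uv$ of $H$ can be represented by distinct, internally disjoint directed paths from $\rho(u)$ to $\rho(v)$, none of which has a root as an internal vertex. When $H$ is a matching, this is the DIRECTED DISJOINT PATHS problem.

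For undirected graphs, the rooted problem is fixed-parameter tractable by the work of Robertson and Seymour [15], and the unrooted problem by the work of Grohe, Kawarabayashi, Marx, and Wollan [8]. Faster algorithms for undirected disjoint paths have since been found [12, 1, 3]. For digraphs, Fortune, Hopcroft, and Wyllie [6] proved that two disjoint paths are already NP-hard to find, so the host graph has to be restricted. Our main result is that any fixed surface is enough of a restriction.

**Theorem 1.1.** *Let $H$ be a loopless digraph with $|V(H)|+|E(H)|=k$, and let $G$ be a digraph with $|V(G)|+|E(G)|=n$ whose underlying graph has Euler genus at most $g$. Given $H$, $G$ and $\rho$, one can decide in time $f(k,g)\cdot n^{O(g+1)}$ whether $H$ is a rooted topological subgraph of $G$. Here $f$ is a computable function.*

The two closest results are the following. Schrijver [17] gave an $n^{O(k)}$ algorithm for $k$ disjoint paths in planar digraphs. His method extends to every fixed surface, with an exponent that grows with $k$. Cygan, Marx, Pilipczuk, and Pilipczuk [4] then proved that the planar problem is fixed-parameter tractable. As far as we know, this was open for every other surface, including the torus. Our proof does not use their theorem, and so it also gives a new proof of it, with a worse function $f$.

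For disjoint paths we can allow apex vertices and clique-sums as well. The *torso* of a bag in a tree decomposition is obtained from the graph induced by the bag by turning its intersection with each neighboring bag into a clique. The *adhesion* is the maximum size of such an intersection.

**Theorem 1.2.** *Suppose that $G$ is given with a tree decomposition of adhesion at most $a$ and, in each torso, a set of at most $a$ vertices whose deletion leaves a graph of Euler genus at most $g$. Then* DIRECTED DISJOINT PATHS *with $k$ pairs can be solved in time $f(k,a,g)\cdot n^{O(a+g+1)}$.*

This covers every ingredient of the graph minor structure theorem except vortices. Thilikos and Wiederrecht [18] determined which minor-closed classes have such decompositions.

In undirected graphs, the result of [8] shows that the roots can be dispensed with. This is false for digraphs, under the usual complexity assumption.

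**Theorem 1.3.** *It is W[1]-hard, parameterized by $|V(H)|$, to decide whether a planar acyclic digraph $G$ contains a subdivision of $H$.*

Finally, we confirm the conjecture made in the last section of [8]. The proof is independent of the rest of the paper. It is a short reduction to a theorem of Schirrmacher, Siebertz, Stamoulis, Thilikos, and Vigny [16].

**Theorem 1.4.** *Given undirected graphs $H$ and $G$, one can decide in time $f(H)\cdot n^3$ whether $H$ has a strong immersion in $G$.*

Theorem 1.1 has three limitations. The exponent depends on $g$, we do not handle vortices, and we obtain no useful estimate of $f$.

Let us outline its proof. Schrijver's algorithm searches one homotopy class of solutions in polynomial time, so the task is to produce a short list of classes. As in [4], we measure a curve by the number of times that the edges crossing it change direction. We cut the surface into discs and annuli along curves of small measure. The annuli contain many concentric cycles of alternating orientation, and a suitable solution traverses them only a few times. This part follows the plan of [4], where alternation, rings, unique solutions and reference winding numbers were introduced for this problem, but our proofs are different.

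The main difficulty is that a solution may cross a curve arbitrarily often in one direction. In the plane this happens because of spirals. On other surfaces, the order in which the solution returns to the curve is described by an interval exchange, which may be much more complicated. We do not try to describe it directly. We guess the ordinary homology class of the solution, which costs $n^{O(g)}$, and compare the solution with uncolored flows in this class, which are easy to compute. Suppose that some flow crosses the curve much less often than the solution. Then the difference of their height functions is almost constant on many disjoint closed curves, and the solution can be unwound between two of them. Hence a minimal solution is close to an extremal flow, and its interval exchange can be read off that flow up to a bounded error.

## 2 Flows

We treat the components of $G$ separately. Thus we assume that $G$ is connected, loopless and cellularly embedded in a closed surface $\Sigma$ of Euler genus at most $g$ (see [14]). We subdivide edges whenever convenient. Deleting a small open disc around each root gives a surface $\Sigma^\circ$, whose boundary circles are called *holes*. A *solution* is a subgraph formed by the required paths. In $\Sigma^\circ$ it consists of at most $k$ disjoint arcs.

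A quantity is *bounded* if it is at most a computable function of $k$ and $g$. We write $a\approx b$ if $|a-b|$ is bounded.

We use the following standard facts about a surface of Euler genus $g$ with $b$ holes and punctures. Disjoint essential simple arcs fall into $O(g+b)$ homotopy classes, and so do disjoint essential two-sided simple closed curves. Two of them in the same class are *parallel*, that is, they cobound a rectangle or an annulus.

Unless stated otherwise, curves are in general position and avoid vertices. Each curve carries a local orientation of the surface along with it. It crosses an edge *positively* if it passes from the right of the edge to the left. A curve is *one-way* if all its crossings have the same sign. It is *local* if it stays close to one non-root vertex and crosses each edge at most once. A *segment* is a one-way or local curve. A solution crosses a local segment at most twice.

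A *flow* is a set of edges in which entering and leaving edges alternate around every non-root vertex. A *colored flow* is a flow whose edges are colored by elements of $E(H)$ so that

1. at most one color appears at each non-root vertex, and
2. the color $uv$ has net outflow $1$ at $\rho(u)$ and appears at no root other than $\rho(u)$ and $\rho(v)$.

Every solution is a colored flow, and every colored flow contains a solution.

### 2.1 Words

Let $F$ be the free group on $E(H)$. The *word* of a colored flow along a curve is the element of $F$ obtained by multiplying the colors crossed, with exponents $\pm1$ given by the signs. The next lemma is Schrijver's [17]. We include a proof in order to cover nonorientable surfaces.

**Lemma 2.1.** *Let $M$ be a graph drawn in $\Sigma^\circ$ that contains the holes and has only discs as faces. Suppose that a word is given for each edge of $M$. In polynomial time we can find a solution, or conclude that no colored flow has these words.*

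*Proof.* Suppose that some colored flow has these words. Lift it to the oriented universal cover of $\Sigma^\circ$. For a lifted face $u$, let $\phi(u)\in F$ be the word along any curve from a fixed lifted vertex of $M$ to $u$. For each deck transformation $\gamma$ we have $\phi(\gamma u)=\alpha_\gamma(\phi(u))$. Here $\alpha_\gamma(x)=a_\gamma x$ if $\gamma$ preserves orientation, and $\alpha_\gamma(x)=a_\gamma\bar x$ otherwise, where the bar is the automorphism inverting every generator. The element $a_\gamma$ is the word along a loop, so it can be computed from the input.

Conversely, any $\phi$ with this equivariance describes a colored flow, provided that two conditions hold.

- Faces at a common vertex have equal or adjacent values in the Cayley tree of $F$.
- The values on the right and the left of an edge are equal, or are $x$ and $xe$ for a color $e$ permitted on that edge.

The net outflows are correct because they are determined by $\alpha$.

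Fix one lift of each face, within distance $O(n)$ of the base point. For each such $u$ and each $a\in F\setminus\{1\}$, introduce a variable saying that $a$ is a prefix of $\phi(u)$. Its two literals say that $\phi(u)$ lies on one or the other side of an edge of the tree. A pair of values violates one of our conditions exactly when the values lie beyond the two ends of a two-edge path, or of a forbidden edge. The maps $\alpha_\gamma$ are automorphisms of the tree. Hence the conditions, and the consistency of the variables, form an infinite 2-CNF formula.

Each variable occurs in polynomially many clauses. Only polynomially many clauses consist of positive literals, since these are the clauses violated when all the chosen lifts have value $1$. In the assignment given by our flow, at most a known polynomial number $B$ of variables are true.

For each variable of a positive clause, compute the set of variables reachable from it by implications $y\to y'$. Discard this set if it has more than $B$ elements. Set all variables outside the remaining sets to false. The finite formula that remains is satisfiable: make true the variables reachable from those variables of positive clauses that are true for our flow. We solve this 2-SAT instance and check whether the resulting edge set contains a path of each color. □

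### 2.2 Heights

On an oriented simply connected domain, a flow $Q$ has a *height* $\phi_Q$, unique up to an additive constant. This is an integer function on the faces that increases by one at each positive crossing with $Q$. (Faces cut by the boundary of a domain are split into their components.) The alternation condition says that faces at a common vertex have heights differing by at most one.

We need a colored version for an oriented annulus $A\subseteq\Sigma^\circ$. Let $\tilde A$ be its universal cover and $T$ a generating translation. A *pattern* $w$ of period $\tau\ge1$ assigns a direction and a color, $\tau$-periodically, to every pair $\{i,i+1\}$ of integers. It is *increasing* if all pairs are directed upwards. A *$w$-height* is an integer function $\phi$ on the faces of $\tilde A$ such that

- $\phi(Tu)=\phi(u)+\tau$;
- faces at a common vertex have values differing by at most one;
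- if the values on the right and the left of an edge differ, then they form a pair of $w$, directed from the right value to the left value.

In the last case we give the edge the color of that pair. We say that $\phi$ *describes* the resulting colored edge set.

The $w$-heights are closed under adding multiples of $\tau$ and under pointwise minimum and maximum; this is the familiar lattice structure of planar flows [11]. Indeed, if the minimum of two $w$-heights takes values $i$ and $i+1$ on the two sides of an edge, then so does the one attaining $i$.

**Observation 2.2.** *Suppose that a $w$-height $\phi$ describes a colored flow in $A$. Let $\phi'$ be a $w$-height such that, along each boundary curve of $A$, the difference $\phi'-\phi$ is a constant multiple of $\tau$. Then replacing the part in $A$ by the edge set described by $\phi'$ gives a colored flow.*

### 2.3 Homologous flows

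We regard flows as integer 1-chains of $\Sigma$, as in [2]. Flows $P$ and $Q$ are *homologous* if $P-Q=\partial\psi$ for an integer 2-chain $\psi$. Given a local orientation, $\psi$ assigns a number to each face. This number changes sign when the orientation is reversed. Locally, $\psi=\phi_P-\phi_Q$ up to a constant.

**Lemma 2.3.** *We can list $(O(kn))^g$ chains $z$, with coefficients of absolute value $O(kn)$, such that every solution equals $z+\partial\xi$ for a listed $z$ and a 2-chain $\xi$.*

*Proof.* Let $z_0$ be a sum of paths in the underlying graph, one from $\rho(u)$ to $\rho(v)$ for each edge $uv$ of $H$. For a solution $P$, the chain $P-z_0$ is a cycle. Take a spanning tree of $G$ and an edge-disjoint spanning tree of the dual; at most $g$ edges belong to neither. Subtracting a boundary $\partial\xi$ with $|\xi|=O(kn)$ makes the cycle vanish on the dual tree. What remains is determined by its coefficients on the leftover edges. □

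Fix $z$. The condition that $z+\partial\xi$ is a flow is a system of inequalities $\pm\xi(u)\pm\xi(v)\le c$. Prescribing the number of crossings with a one-way curve, or bounding a difference of two heights, adds inequalities of the same form. We may assume that $\xi$ is polynomially bounded. Such systems can be solved in polynomial time. More generally, this holds for binary constraints that are closed under the coordinatewise median [10], and in particular for the constraints defining a $w$-height.

## 3 Algorithmic framework

We first construct the graph $M$ to which Lemma 2.1 will be applied. The bounded integer $L$ is fixed in Section 6, independently of this construction.

A *ring* is an essential annulus in the interior of $\Sigma^\circ$ with the following additional structure.

- It contains disjoint parallel essential curves $c_0,\dots,c_{8L},c'_{8L},\dots,c'_0$, in this order, and it is bounded by $c_0$ and $c'_0$.
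- Between $c_{j-1}$ and $c_j$ there is an essential directed cycle $C_j$ of $G$, and these cycles alternate in direction.
- There is a simple curve, the *antenna*, that crosses the annulus between $c_{2L}$ and $c_{6L}$ and consists of a bounded number of segments.

The last two items also hold on the primed side. The annulus between $c_{8L}$ and $c'_{8L}$ is the *core*.

**Lemma 3.1.** *In time $f(k,g)\cdot n^{O(1)}$ we can find a bounded number of disjoint rings and a graph $M$ in $\Sigma^\circ$ with a bounded number of edges, all of whose faces are discs. The graph $M$ consists of the holes, the boundary curves of the cores, one arc across each core, and a graph $M_0$ such that*

1. *the edges of $M_0$ are simple segments avoiding the interiors of the cores, and*
2. *no component of $M_0$ is contained in an annulus between $c_L$ and $c_{8L}$, or between $c'_L$ and $c'_{8L}$.*

*Proof.* For a face $u$, let $d(u)$ be the least number of segments forming a curve from a hole to $u$, with $d(u)=0$ for faces at a hole. Along a segment, $d$ varies by at most one. Let $N_i$ be a regular neighborhood of the union of the closed faces with $d\le i$, chosen inside the interior of $N_{i+1}$. Every component of $N_i$ contains a hole. The other boundary curves of $N_i$ are the *level curves* of level $i$. They run through faces with $d=i+1$.

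The essential level curves fall into $O(k+g)$ parallel classes. A class contains at most two curves of each level, since otherwise a component of $N_i$ would lie in an annulus without holes. For each class with at least $80L+2$ curves, take every fifth curve from one end as $c_0,\dots,c_{8L}$, and likewise from the other end. The resulting annuli are disjoint, and only a bounded number of essential level curves lie outside their cores.

No one-way curve joins $c_{j-1}$ to $c_j$ in the annulus between them, because it would meet three different levels. Consider the faces of this annulus reachable from $c_{j-1}$ by positive crossings only. The edges on the boundary of this set all have it on their left. They form a union of directed cycles that winds once around the annulus, so one of these cycles winds around it in that direction. Negative crossings give the opposite direction. Thus we can choose the cycles $C_j$.

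A *bubble* is a disc bounded by a contractible level curve. Let $x$ be a point in the interior of no bubble, and follow a curve with the fewest segments from $x$ to a hole. Its first entry into each $N_i$ is through an essential level curve, since otherwise $x$ would lie in a bubble. After $j$ segments it is in $N_{d(x)-j}$. Therefore, if a region meets a bounded number of essential level curves, then each of its points outside the bubbles is joined to its boundary by a bounded number of segments.

*Claim.* Let $K$ be a graph in $\Sigma^\circ$ that contains the holes, and suppose that each component of $K$ contains a hole or an essential closed curve. Let $\Omega$ be a face of $K$ that is not a disc and meets a bounded number of essential level curves. Then we can find an essential arc of $\Omega$, possibly with self-crossings, that consists of a bounded number of segments.

*Proof.* Take any essential arc. No component of $K$ lies in a bubble, so $K$ cuts each maximal bubble into discs. Push the parts of the arc in these discs onto their boundaries. Now every point of the arc is joined to the boundary of $\Omega$ by a bounded number of segments. Inserting these connections between consecutive edge crossings expresses the arc, up to homotopy, as a concatenation of arcs with a bounded number of segments each. One of them is essential. With one connection fixed for each face of $G\cup K$, there are polynomially many candidates to test. ◇

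Apply the claim to the annulus between $c_{2L}$ and $c_{6L}$ and erase the loops. Erasing an orientation-preserving loop keeps a one-way curve one-way, so this gives the antenna.

To construct $M_0$, start with $K$ consisting of the holes and the boundaries of the cores. While some face $\Omega$ is neither a disc nor a core, take the arc given by the claim and follow it. Whenever a loop closes that is contractible, or parallel to the boundary component at which the arc starts, erase it. The arc stays essential. If any other loop closes, stop there. Add the resulting simple arc, or simple loop with a tail, to $K$ and to $M_0$.

This either lowers the rank $\mu$ of the fundamental group of $\Omega$, or splits $\Omega$ into two faces of positive ranks with sum $\mu$. Hence the sum of $2\mu-1$ over the faces that are not discs decreases, and there are $O(k+g)$ steps.

Condition 2 is maintained. Indeed, suppose that a new curve is disjoint from $M_0$ and lies between $c_L$ and $c_{8L}$. By induction, the region it cuts off in this annulus contains no part of $M_0$. So the curve is an inessential arc, or has a loop that would have been erased.

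Finally, add an arc across each core. □

Let $\mathcal C$ be the union of the cycles $C_j$ on both sides of all rings. These cycles are vertex-disjoint. A one-way curve that enters the zone between two consecutive cycles cannot leave it, so it crosses $\mathcal C$ at most twice. We cut out a short local segment around each such crossing.

Let $S_1,\dots,S_q$ be the remaining one-way segments of $M_0$ and of the antennas. Their number is bounded, each is simple, and none crosses $\mathcal C$. We choose the local orientations so that all their crossings are positive. Their endpoints are called *corners*. Let $x_j(Q)$ be the number of crossings of a flow $Q$ with $S_j$.

Suppose from now on that there is a solution. **Fix a solution $P$ for which $(x_1(P),\dots,x_q(P))$ is lexicographically least and, subject to this, the number of edges outside $\mathcal C$ is least.**

**Observation 3.2.** *$P$ is the only solution in $P\cup\mathcal C$.*

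*Proof.* Another solution in $P\cup\mathcal C$ crosses no $S_j$ more often than $P$ does. So it uses every edge of $P$ outside $\mathcal C$. These edges determine its paths, because at most one edge of $\mathcal C$ leaves each vertex. □

In Sections 4–6 we prove the following.

**Theorem 3.3.** *In time $f(k,g)\cdot n^{O(g+1)}$ we can list assignments of words to the edges of $M$ such that, if there is a solution, then some colored flow has one of the listed assignments.*

Theorem 1.1 follows by applying Lemma 2.1 to every member of the list. To *guess* an object will mean to branch over all possibilities for it. We begin by guessing the chain $z$ of Lemma 2.3 that belongs to $P$. All later guesses have a bounded number of possibilities.

## 4 Rerouting in a band

Consider at most $k$ disjoint directed arcs between holes of $\Sigma^\circ$. A *band* for them is a rectangle $B$ embedded in the interior of $\Sigma^\circ$ that meets the arcs in subarcs, its *strands*, each joining the two *ends* of $B$. A *lengthwise curve* is a curve in $B$ that joins the two ends; it may pass through vertices. The parts of the arcs outside $B$ are the *outer pieces*.

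A *shortcut* is a noncrossing matching of a proper subset of the endpoints of the strands. Its chords must lead from entry points to exit points. Together with some of the outer pieces, they must form directed arcs with the same pairs of endpoints as the original arcs.

A band with exactly two strands, which belong to the same arc and have opposite directions, has a shortcut consisting of one chord. Wide bands have shortcuts too. The undirected version of this statement underlies the irrelevant vertex theorem on surfaces; see [7].

**Lemma 4.1.** *There is a computable $m=m(k,g)\ge2$ such that every band with $m$ strands has a shortcut.*

*Proof.* Suppose that there are bands without shortcuts whose numbers of strands increase without bound. No outer piece of such a band cuts off a disc from $\Sigma^\circ\setminus B$. Indeed, an innermost such piece would either close a strand into a cycle, or join two neighboring strands at the same end, which gives a shortcut.

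Hence the outer pieces with both endpoints on $B$ form $O(k+g)$ parallel classes. The endpoints of each class form two intervals on the boundary of $B$. The *type* of the band records

- the cyclic order of these intervals and of the at most $2k$ points leading to holes,
- the endpoint of an arc to which each of those points leads, and
- which intervals are paired, and whether their orders are reversed.

There are finitely many types, so we may assume that all the bands have the same type.

The directions of the pieces in a class form a word over $\{+,-\}$. By Higman's lemma [9], there are two bands such that each word of the smaller is a subsequence of the corresponding word of the larger. Keep only the corresponding pieces of the larger band, together with those leading to holes. Join them in the way the strands of the smaller band do. This is a shortcut, a contradiction.

A shortcut for some consecutive strands extends to the whole band, so every sufficiently large $m$ works. For a given $m$ there are finitely many configurations up to homeomorphism, and they can be enumerated. Thus a suitable $m$ can be computed. □

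We use the following special case of a theorem of Ding, Schrijver, and Seymour.

**Theorem 4.2 ([5]).** *Let a digraph be drawn in a disc, and let a noncrossing directed matching of some of its boundary vertices be given. The matching is realized by disjoint directed paths if and only if the following holds for every curve between two boundary points not in the graph. The chords separating the endpoints of the curve can be assigned, in order, to distinct successive intersections of the curve with the graph, each of which is a vertex or an edge crossing in the direction of its chord.*

**Lemma 4.3.** *Let $P\subseteq G_0\subseteq G$, and let $B$ be a band for $P$ with a shortcut. Either the shortcut is realized by disjoint paths of $G_0$ in $B$, or a lengthwise curve violates the condition of Theorem 4.2.*

*Proof.* Consider a curve whose endpoints are not on opposite ends. One of the two boundary arcs between its endpoints meets at most one end of $B$. Each chord separating the endpoints of the curve has exactly one endpoint on this arc. The strand at that point also separates the endpoints of the curve. These strands do so in the same order and directions as the chords. Their first intersections with the curve give the required assignment. □

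Call a band *deep* if every lengthwise curve contains a subcurve crossing an annulus between $c_j$ and $c_{j+2m}$, or between $c'_j$ and $c'_{j+2m}$, in some ring.

**Lemma 4.4.** *No deep band for $P$ has $m$ strands, or exactly two oppositely directed strands of the same path.*

*Proof.* Such a band has a shortcut with at most $m$ chords. Every lengthwise curve meets $2m$ disjoint cycles of $\mathcal C$ with alternating directions, and any sequence of $m$ directions can be assigned to these. By Lemma 4.3, the shortcut is realized in $P\cup\mathcal C$. This contradicts Observation 3.2. □

## 5 One-way segments

In this section we find the words of $P$ along $S_1,\dots,S_q$.

### 5.1 The return map

Fix $S=S_j$, and number its crossings with $P$ from $1$ to $x=x_j(P)$. From each crossing, follow $P$ forward until it returns to $S$ or reaches a hole. We call the resulting subpaths *pieces*. All pieces leave $S$ on the same side, and those that return arrive on the other side.

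Group the returning pieces by homotopy in the surface cut along $S$ and punctured at the corners. Put each piece that ends at a hole in a class of its own. There is a bounded upper bound $c$ on the number of classes. The starting points of a class form an interval, because a piece that starts between two parallel pieces is trapped in their rectangle.

On each returning class, the *return map* $r$ is a translation or a reflection of integers. It is a reflection exactly when the pieces reverse the local orientation. The map $r$ is injective. It has no periodic point, since $P$ has no cycle in $\Sigma^\circ$.

A *block* is a set of $m$ consecutive crossings. If a block $J$ lies in one class, then $r(J)$ is a block. Otherwise we leave $r(J)$ undefined. This partitions the blocks into maximal sequences $J,r(J),r^2(J),\dots$, called *orbits*. Each orbit ends in a block meeting two classes, so there are at most $cm$ orbits.

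Suppose that $J,r(J),\dots,r^p(J)$, with $p\ge1$, are pairwise disjoint, except possibly for the first and the last. Their pieces sweep out a band with $m$ strands, all in the same direction, which contains no corner. We trim it slightly, so that its ends run just beside $S$.

**Lemma 5.1.** *This band has a simple lengthwise curve, avoiding vertices, with the following property when it is traversed in a suitable direction. For every flow $Q$, the function $\phi_P-\phi_Q$ never falls more than $2m$ below an earlier value.*

*Proof.* We look for a lengthwise curve and a sign such that fewer than $m$ of its intersections with $G$ are vertices or crossings of that sign. If a part of some $S_i$ is a lengthwise curve, then it is such a curve. Suppose that none is.

Take a shortcut. Its chords all lead from one end to the other. Suppose that it is realized in $G$. Within the band, a one-way curve crosses a path once if the path separates its endpoints, and otherwise not at all. By the proof of Lemma 4.3, no part of any $S_i$ is then crossed more often than before. Moreover, the shortcut omits an endpoint of a strand, and with it the adjacent crossing of $S$. This contradicts the choice of $P$.

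Hence a lengthwise curve violates the condition of Theorem 4.2. The chords separating its endpoints all cross it with the same sign, so it is the curve we want.

Erase its loops and push it off the vertices. Traversed in one of the two directions, $\phi_Q$ never rises more than $m$ above an earlier value. The height $\phi_P$ varies by at most $m$ in the band. □

We call this a *monotone curve*. If $\phi_P-\phi_Q\approx\ell$ at both of its endpoints, then $\phi_P-\phi_Q\approx\ell$ all along it.

### 5.2 The number of crossings

The next lemma is the main step of the proof.

**Lemma 5.2.** *There are bounded numbers $N_1,\dots,N_q$ with the following property. Let $Q$ be a flow with $P-Q=\partial\psi$ and $x_i(Q)=x_i(P)$ for all $i<j$. Then along $S_j$ the function $\psi$ never rises more than $N_j$ above an earlier value.*

*Proof.* We use induction on $j$. For $i<j$, the function $\psi$ has the same value at both ends of $S_i$. So it varies by at most $2N_i$ along $S_i$.

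Suppose that along $S=S_j$ the function $\psi$ rises by more than $N_j$ after a point $u$. None of the bounds below depends on $N_j$, and we obtain a contradiction when $N_j$ is large enough.

Put $s=2cm+m$. For each value $\ell>\psi(u)+3s$ attained during the rise, consider the first point after $u$ at which $\psi=\ell$. Let $W_\ell$ be a part of $S$ that ends there and contains exactly $3s$ crossings of $P$. Along $S$, the function $\psi$ increases only at crossings of $P$, and by one at a time. Hence $\ell-3s\le\psi\le\ell$ on $W_\ell$.

*Claim 1.* If $|\ell|$ exceeds a bounded threshold, then there is an essential two-sided simple closed curve $\kappa_\ell$ on which $\psi\approx\ell$. It consists of a monotone curve and an arc along $W_\ell$.

*Proof.* Call a block *central* if it lies among the middle $s$ crossings of $W_\ell$. There are $2cm+1$ central blocks. Three of them lie in one orbit, and two of those are related by a translation.

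Choose a central block $J$ and $p\ge1$, with $p$ least, such that $r^p$ acts on $J$ as a translation and $r^p(J)$ is central or overlaps $J$.

Suppose that two of $J,\dots,r^p(J)$ overlap and are $a<p$ steps apart. By injectivity, $r^a(J)$ overlaps $J$. By minimality, $r^a$ acts on $J$ as a reflection. But then every point of the overlap is periodic, which is impossible. So Lemma 5.1 applies.

Both endpoints of the monotone curve are at $W_\ell$, with matching orientations. Hence $\psi\approx\ell$ along it. Close it by an arc along $W_\ell$.

This arc can cross the monotone curve only at an intermediate block lying between $J$ and $r^p(J)$. Such a block is central, so by minimality it is reached with reversed orientation. There the value of $\psi$ along the monotone curve would be $\approx-\ell$, which is impossible for large $|\ell|$. Thus the closed curve is simple, and it is two-sided.

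Up to sign, its algebraic crossing number with $P$ is the displacement of $J$ under $r^p$. This is bounded and nonzero. In particular, the curve is essential. ◇

Choose many values $\ell$ whose absolute values are far apart. Their curves $\kappa_\ell$ are disjoint. Many of them are parallel in $\Sigma^\circ$ punctured at the corners and at $u$. For at least half of those, the local orientation of $S$ at $W_\ell$ agrees with one fixed orientation of the annulus that they span. By the Erdős–Szekeres theorem, we find among them values $a<b<b'$ such that $\kappa_b$ lies between $\kappa_a$ and $\kappa_{b'}$.

Let $A$ be the annulus between $\kappa_a$ and $\kappa_b$. It contains no corner. Let $\phi$ be the height of $P$ on $\tilde A$, and choose $T$ so that $\phi$ has period $\tau>0$. By Claim 1, $\tau$ is bounded.

*Claim 2.* There is an increasing pattern $w$ such that $\phi$ is a $w$-height describing $P$ in $A$.

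*Proof.* Say that a lifted edge of $P$ has *level* $i$ if the heights on its sides are $i$ and $i+1$. We must show that the level determines the color.

A boundary line of $\tilde A$ runs alternately through lifts of a band and along lifts of $S$. The levels of the strands in the $t$-th band form an interval $I+t\tau$. On the lift of $S$ between bands $t$ and $t+1$, take the part spanned by the two blocks. Its levels form the convex hull of $I+t\tau$ and $I+(t+1)\tau$.

A level occurs at most once in each of these bands and parts, and those in which it occurs are consecutive. Consecutive occurrences belong to the same path. Hence all crossings of level $i$ with one boundary line have the same color.

Every component of $P$ in $\tilde A$ ends on the boundary. Some component of level $i$ joins the two boundary lines, since $\phi$ tends to $-\infty$ and $+\infty$ at the two ends of the strip. The claim follows. ◇

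The function $\phi-\psi$ is a height of $Q$, so it is a $w$-height too. Put
$$\phi'=\max\Bigl(\phi-\tau,\ \min\bigl(\phi,\ \phi-\psi+\lfloor (a+b)/2\rfloor\bigr)\Bigr).$$
Then $\phi'=\phi$ along $\kappa_a$ and $\phi'=\phi-\tau$ along $\kappa_b$. By Observation 2.2, we obtain a colored flow $P'$.

The number of crossings with a part of a one-way segment in $A$ is the absolute difference of the heights at its endpoints. So this number changes only for parts that join $\kappa_a$ to $\kappa_b$. For $i<j$, the segment $S_i$ has no such part, because $b-a$ is much larger than $2N_i$.

The segment $S$ does have one. Follow $S$ backwards from a point of $W_b\cap\kappa_b$ to $u$. It must leave the annulus between $\kappa_a$ and $\kappa_{b'}$. On the way $\psi\le b$, so it leaves through $\kappa_a$. We thus get a part of $S$ running forwards from $\kappa_a$ to $\kappa_b$. Along it, $\phi$ increases at least as much as $\psi$, and hence by at least $b-a$ minus a bounded amount.

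Any other part of $S$ joining $\kappa_a$ to $\kappa_b$ is disjoint from this one. So it has a lift between two consecutive lifts of this one. The height $\phi$ varies by a bounded amount during one turn around $\kappa_a$ or $\kappa_b$. Hence along every such part, $\phi$ increases by more than $\tau$ from $\kappa_a$ to $\kappa_b$, and $P'$ crosses the part $\tau$ fewer times than $P$ does.

A solution contained in $P'$ now contradicts the choice of $P$. □

The total change of $\psi$ along $S_j$ is $x_j(P)-x_j(Q)$. We can therefore guess the numbers $x_j(P)$ one at a time. Given the earlier ones, compute the minimum of $x_j(Q)$ over the flows $Q=z+\partial\xi$ that agree with them. By Lemma 5.2, $x_j(P)$ exceeds this minimum by a number between $0$ and $N_j$.

A *reference flow* is a flow $Q=z+\partial\xi$ with $x_j(Q)=x_j(P)$ for all $j$. The solution $P$ is one. Lemma 5.2 gives the following.

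**Corollary 5.3.** *If $Q$ is a reference flow and $P-Q=\partial\psi$, then $\psi$ varies by a bounded amount along each $S_j$.*

### 5.3 The words

**Lemma 5.4.** *For each $j$ we can compute a bounded list of words that contains the word of $P$ along $S_j$.*

*Proof.* Let $S=S_j$. A *breakpoint* of $P$ is an index $i$ such that the crossings $i$ and $i+1$ lie in different classes. It suffices to find a bounded set containing all breakpoints. We then guess the following:

- the breakpoints themselves;
- which pieces end at holes, and their colors;
- which classes are reflected;
- the order along $S$ of the images of the classes and of the at most $k$ crossings without a preimage.

This determines $r$. The color of each crossing is found by iterating $r$.

For a reference flow $Q$, let $\psi_0$ be the value of $\psi$ at the start of $S$. Then $\psi\approx\psi_0$ on $S$.

Suppose that some reflected class contains a block. Then $\Sigma$ is nonorientable and $\psi$ is unique. The values of $\psi$ at the two endpoints of the monotone curve of this block are $\approx\psi_0$ and $\approx-\psi_0$. This curve does not depend on $Q$. So by Lemma 5.1, there is a bounded $C$ such that either $\psi_0\le C$ for all reference flows, or $\psi_0\ge-C$ for all of them. For $Q=P$ we have $\psi_0=0$. Hence a reference flow that maximizes $\xi$ at the start of $S$, or one that minimizes it, has $\psi_0\approx0$. We guess which, and compute such a $Q$.

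With this choice, consider any block lying in a class, reflected or not. Along its monotone curve we have $\psi\approx\psi_0$.

Split $Q$ into disjoint directed curves, by pairing consecutive entering and leaving edges at each vertex. It crosses $S$ exactly $x$ times. Group its pieces by homotopy, now also for pieces that end at holes. As before, the classes form a bounded number of intervals. So $Q$ has a bounded number of breakpoints, which we can compute.

*Claim.* There is a bounded $D$ such that, if the crossings $i-D,\dots,i+D$ of $P$ lie in one class, then the $i$-th piece of $Q$ is homotopic to the pieces of that class.

*Proof.* Normalize $\phi_P$ and $\phi_Q$ to vanish at the start of $S$, and continue them into the rectangle of the class. Take the monotone curves of the first and the last block of $[i-D,i+D]$. Along both of them, $\phi_Q\approx\phi_P$. For large $D$, it follows that $\phi_Q<i-1$ on the first curve and $\phi_Q>i$ on the second.

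The $i$-th piece of $Q$ has heights $i-1$ and $i$ on its sides. So it starts between the two curves and crosses neither. It therefore runs to the other end of the rectangle. ◇

Let $i$ be a breakpoint of $P$ at distance more than $(c+1)(2D+1)$ from $1$ and from $x$. Within this distance on each side of $i$, there is an index to which the claim applies. The two corresponding pieces of $Q$ are not homotopic, so $Q$ has a breakpoint between them.

Thus every breakpoint of $P$ is within bounded distance of $1$, of $x$, or of a breakpoint of $Q$. □

## 6 Rings

It remains to find words for the edges of $M$ that belong to cores. Statements about the unprimed side of a ring apply equally to the primed side.

### 6.1 The solution inside a ring

Let $m_1$ be a sufficiently large absolute constant times $(k+g)m$, and put $L=2m_1+2m+2$.

**Lemma 6.1.** *Let $R$ be a subpath of $P$ inside a ring, with both endpoints on $c_j$ and otherwise disjoint from $c_j$. Then $R$ meets neither $c_{j+L}$ nor $c_{j-L}$ (whenever these exist).*

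*Proof.* Suppose that $R$ meets $c_{j+L}$; the other case is the same. Together with an arc of $c_j$, the path $R$ bounds a disc $\Delta$ in the ring. Every component $R'$ of $P\cap\Delta$ cuts off a disc *beneath* it. The maximal other components in that disc are the *children* of $R'$. In this proof, faces and one-way curves refer to the graph $P\cup\mathcal C$ restricted to $\Delta$.

*Claim.* Every face that lies beneath $R'$ and is incident with an edge of $R'$ is joined by a one-way curve to a face touching $c_j$ or a child of $R'$. This curve stays between $R'$ and its children.

*Proof.* Orient $\Delta$ so that the disc beneath $R'$ is on its left. Let $U$ consist of the faces beneath $R'$ that touch $c_j$, touch a child, or lie beneath a child. Whenever $U$ contains the face on the right of an edge, add the face on its left.

Every edge with exactly one side in $U$ now has $U$ on its left. These edges are balanced at every vertex. They avoid the children, and they meet $c_j$ only at the endpoints of $R'$. So they contain a directed path that can replace $R'$. By Observation 3.2, this path is $R'$. Thus all faces along the left of $R'$ belong to $U$, which proves the claim. ◇

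We construct a simple curve $\gamma$. It starts by crossing an edge of $R$ at $c_{j+L}$. It follows the one-way curve of the claim to a child, walks around a vertex of this child, and crosses one of its edges. Then it repeats this step.

A one-way curve cannot cross two consecutive cycles of the ring. So each step moves back towards $c_j$ by at most two cycles. By the choice of $L$, we can continue until $\gamma$ has crossed $m_1$ nested components, and $\gamma$ stays beyond $c_{j+2m}$. It crosses each of these components once and meets $P$ nowhere else.

Cut $\Sigma^\circ$ along $\gamma$, and consider the resulting pieces of $P$.

Suppose first that some piece cuts off a disc. An innermost such piece joins two consecutive crossings on the same side of $\gamma$. Let these crossings lie on $R'$ and its child $R''$. The disc contains the region between $R'$ and its children on this side of $\gamma$. This region is bounded in part by an arc of $c_j$ beginning at an endpoint of $R'$. Cut the disc along this arc, and slightly thicken the part incident with $\gamma$. The result is a band with two oppositely directed strands of one path, and its ends lie at $\gamma$ and at $c_j$. A lengthwise curve starting at $\gamma$ is confined by $R'$ until it reaches $c_j$. So the band is deep, contrary to Lemma 4.4.

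Otherwise the pieces form $O(k+g)$ parallel classes. By the choice of $m_1$, some $m$ consecutive crossings on one side of $\gamma$ are the endpoints of parallel pieces, which form a band. A lengthwise curve starts in the part of $\Delta$ between the first and the last of the corresponding $m$ nested components, on that side of $\gamma$. The other end of the band is not in this part, and the curve can leave it only through $c_j$. Again the band is deep, a contradiction. □

A *traversal* is a component of the intersection of $P$ with the ring that joins $c_0$ to $c'_0$. Let $A^*$ be the annulus between $c_L$ and $c'_L$. By Lemma 6.1, only traversals meet $A^*$.

**Lemma 6.2.** *A ring has fewer than $m$ traversals.*

*Proof.* Otherwise $m$ consecutive traversals are the strands of a band. Its ends follow $c_0$ and $c'_0$, with detours around the components that are not traversals. These ends avoid $A^*$, so the band is deep. □

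We guess the number $\tau$ of traversals, and their directions and colors in cyclic order. If $\tau=0$, then all words in the core are trivial.

Otherwise the guess defines a pattern $w$ of period $\tau$. Numbering the regions between the lifted traversals consecutively gives a $w$-height $\phi$ on $A^*$ that describes $P$. If all traversals have the same direction, we call the ring *coherent*, and number the regions so that $w$ is increasing.

### 6.2 Choosing the winding

The traversals may wind around the ring many times. The solution $P$ need not wind by an amount that we can guess, but we can change it so that it does.

**Lemma 6.3.** *Let $\tau\ge1$. After a bounded number of guesses, we can compute a $w$-height $\chi$ on $A^*$ such that $\delta=\phi-\chi$ has the following properties.*

1. *The function $\delta$ varies by a bounded amount along every part of an edge of $M_0$ in $A^*$.*
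2. *There is an essential simple closed curve $\kappa$ between $c_L$ and $c_{7L}$ on which $\delta$ varies by a bounded amount. There is such a curve $\kappa'$ on the primed side too.*

*Proof.* Choose a bounded $X>m$ such that, on any $S_j$ with more than $X$ crossings, and after excluding any $m$ crossings, some class still contains a block. Call a side of the ring *light* if $P$ crosses each segment of its antenna at most $X$ times. Since we know the numbers $x_j(P)$, we know which sides are light.

Consider a light side. In the lift of the annulus between $c_{2L}$ and $c_{6L}$, let $Y$ be the rectangle between two consecutive lifts of the antenna. Let $u_0$ be a face on one of these lifts. Then $\phi\approx\phi(u_0)$ along both of them.

Take a lifted traversal through a point of $Y$ on the lift of $c_{4L}$, and follow it in both directions until it leaves $Y$. By Lemma 6.1, it cannot leave twice through $c_{2L}$ or twice through $c_{6L}$. So it meets one of the two lifts of the antenna, or separates them. In both cases the heights on its sides are $\approx\phi(u_0)$. Hence there is a bounded $X'$ such that
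$$|\phi(u)-\phi(u_0)|\le X'\quad\text{for every face $u$ met in $Y$ by the lift of $c_{4L}$.}\tag{$*$}$$

If $\chi$ also satisfies $(*)$, then property 2 holds on this side with $\kappa=c_{4L}$.

*Case 1: The ring is not coherent.* Along a one-way curve, a $w$-height moves along a directed path of $w$ or its reverse. So it changes fewer than $\tau$ times. Hence property 1 holds for every $\chi$, and both sides are light. We compute any $w$-height $\chi$ that satisfies $(*)$ on both sides. One exists, namely $\phi$.

*Case 2: The ring is coherent.* We compute a reference flow $Q$ whose height $\chi$ on the lift of $A^*$ satisfies $(*)$ on each light side. One exists, namely $P$. Then $\delta=\psi$ up to a constant, and Corollary 5.3 gives property 1.

On a side that is not light, some segment $S$ of the antenna has more than $X$ crossings. At most $\tau$ of them are the last crossing of their traversal with $S$. Take a block in one class that avoids these. Its pieces are subpaths of traversals, so by Lemma 6.1 they stay between $c_L$ and $c_{7L}$. Hence so does their band.

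Close the monotone curve of this band by an arc along $S$. This gives a simple closed curve $\kappa$. It is essential, because its algebraic crossing number with $P$ is, up to sign, the nonzero displacement of the block. By Corollary 5.3 and Lemma 5.1, $\delta$ varies by a bounded amount on $\kappa$. □

### 6.3 Proof of Theorem 3.3

Consider a ring with $\tau\ge1$, and let $A$ be the annulus between $\kappa$ and $\kappa'$. It contains the core. Let $Z$ consist of $\kappa$ and the part of $M_0$ between $\kappa$ and the core. Define $Z'$ in the same way on the primed side.

By condition 2 of Lemma 3.1, every point of $M_0\cap Z$ is joined to $\kappa$ within $Z$ by a bounded number of parts of edges. So Lemma 6.3 gives numbers $\delta_0$ and $\delta_1$ with $\delta\approx\delta_0$ on $Z$ and $\delta\approx\delta_1$ on $Z'$. By symmetry, assume that $\delta_0\le\delta_1$.

Choose multiples $b_0\approx\delta_0$ and $b_1\approx\delta_1$ of $\tau$ such that $\delta\le b_0$ on $Z$ and $\delta\ge b_1$ on $Z'$. If $b_1\le b_0$, then $\delta_0\approx\delta_1$, and we put $\phi'=\phi$. Otherwise we put
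$$\phi'=\max\bigl(\phi-(b_1-b_0),\ \min(\phi,\ \chi+b_0)\bigr).$$
In the second case, $\phi'=\phi$ on $Z$ and $\phi'=\phi-(b_1-b_0)$ on $Z'$.

In both cases $\phi'\approx\chi+b_0$ on $Z\cup Z'$, and Observation 2.2 allows us to replace $\phi$ by $\phi'$ in $A$. The rings are disjoint, so we can do this in all of them. Let $P^*$ be the resulting colored flow.

We can now guess the words of $P^*$ on all edges of $M$.

- **One-way edges of $M_0$.** Here $P^*$ has the same words as $P$, and Lemma 5.4 applies.
- **Local edges of $M_0$ and edges on holes.** Again $P^*$ has the same words as $P$. These have length at most $2k$.
- **Edges belonging to a core.** Each boundary curve of the core meets $M_0$, because the faces outside the cores are discs. We may assume that all vertices of $M$ on these curves, including the endpoints of the arc across the core, lie in $M_0$. They then lie in $Z\cup Z'$, so we can guess the values of $\phi'-b_0$ there from those of $\chi$. As $b_0$ is a multiple of $\tau$, the word of an edge is read off $w$ between these values at the endpoints of a lift.

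There are $(O(kn))^g$ choices of $z$, and a bounded number of choices for everything else. Each branch takes time $f(k,g)\cdot n^{O(1)}$, by Section 2.3. This proves Theorem 3.3, and hence Theorem 1.1. □

## 7 Clique-sums and unrooted patterns

*Proof (of Theorem 1.2).* We first refine the decomposition. Let $A_t$ be the given set in the torso at node $t$, and embed the rest of this torso. While there is a noncontractible triangle, move its vertices to $A_t$ and cut the surface along it. This lowers the Euler genus or splits a surface into two of positive Euler genus, so it happens at most $2g$ times.

Next, split the node along $A_t$, and along the union of $A_t$ with any separating triangle, as long as possible. A $K_4$ whose triangles are contractible lies in a disc, so any further vertex is separated from one of its vertices by one of its triangles. Thus each embedded part is now either $K_4$-free or equal to $K_4$. In the second case we move it to $A_t$. All sets $A_t$ and all adhesion sets have size $O(a+g+1)$.

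Root the decomposition and assign each edge of $G$ to one bag containing it. Let $G_t$ consist of the bags and the edges at $t$ and below. Let $R_t$ consist of the adhesion set between $t$ and its parent, and the terminals in $G_t$. Consider the digraphs on $R_t$ in which all in- and out-degrees are at most one and each terminal has total degree at most one. Working upwards, we determine which of them are rooted topological subgraphs of $G_t$.

Let $X$ be the union of $A_t$ and the parent adhesion set. Guess the at most two edges used at each vertex of $X$. Call a child $t'$ *special* if $G_{t'}$ contains a guessed edge, or a terminal outside the bag of $t$. The number of special children is $O(k+a+g)$. For each of them, guess an entry of its table.

Every other child is used only between the at most three vertices of its adhesion set outside $X$. Replace it by an edge $uv$ for each such pair that it joins by a directed path with no internal vertex in the bag of $t$. These edges can be drawn along edges of the torso. Any two edges replacing the same child share a vertex, so they cannot be used by different paths. A path using two of them expands to a walk, which can be shortened.

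Finally, guess how the remaining subpaths connect the following vertices outside $X$: the terminals in the bag, the endpoints of the guessed edges, and the adhesion sets of the special children. The number of these vertices depends only on $k$, $a$ and $g$. Theorem 1.1 decides whether the subpaths exist. □

*Proof (of Theorem 1.3).* We reduce from GRID TILING WITH $\le$, which is W[1]-hard [13]. Here sets $U_{ij}\subseteq[N]^2$ are given for $i,j\in[p]$, with parameter $p$. The task is to choose $(a_{ij},b_{ij})\in U_{ij}$ so that $a_{ij}\le a_{i+1,j}$ and $b_{ij}\le b_{i,j+1}$.

Start with a square grid of side $p(N+1)$ whose edges point right and up. Divide it into $p^2$ squares of side $N+1$. In square $(i,j)$, mark the vertex in column $b$ and row $a$ for each $(a,b)\in U_{ij}$. Number the squares from $1$ to $p^2$. Give each marked vertex of square number $t$ exactly $5t$ new out-neighbors and $5(p^2+1-t)$ new in-neighbors, all of degree one. The result $G$ is planar and acyclic.

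Let $H$ be the $p\times p$ grid with edges pointing right and up, with the same numbers of leaves attached to its $t$-th vertex.

In a subdivision of $H$ in $G$, the degrees force each grid vertex of $H$ to be a marked vertex of the corresponding square. Directed paths decrease neither coordinate, so the marked vertices satisfy the required inequalities.

Conversely, suppose that a choice satisfies the inequalities. Route each horizontal edge of $H$ right to the last column of its square, then up to the row of its target, and then right. Route the vertical edges symmetrically. No marked vertex lies in a last row or column, so these paths are internally disjoint. □

## 8 Strong immersion

In this section graphs are undirected and $H$ is simple. A *strong immersion* of $H$ in $G$ maps the vertices of $H$ to distinct vertices of $G$, and its edges to edge-disjoint paths between the images of their ends. No image of a vertex may be internal to a path.

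Disjoint-paths logic is first-order logic extended by predicates asserting that given pairs of vertices are joined by disjoint paths. It is proved in [16] that a sentence $\varphi$ of this logic can be evaluated in time $f(\varphi,t)\cdot|V(G)|^3$ on vertex-colored graphs $G$ with no subdivision of $K_t$.

*Proof (of Theorem 1.4).* Let $H$ have $h$ vertices and $\ell\ge1$ edges. We use a variant of the auxiliary graph of [8]. Replace each vertex $v$ of $G$ by a clique $K_v=\{v^1,\dots,v^\ell\}$, where $v^i$ has color $i$. Replace each edge $uv$ by a vertex adjacent to all of $K_u\cup K_v$. Call the result $G'$. Internally disjoint paths between the cliques project to edge-disjoint trails of $G$.

Put $s=\ell h^3+3$ and $t=\ell s$. Use the algorithm of [8] to test whether $G'$ contains a subdivision of $K_t$.

Suppose that it does. Since $t-1>2\ell$, its branch vertices lie in the cliques. So $s$ of them lie in different cliques. Call a triple of these *bad* if the path between two of them meets the clique of the third. There are at most $\ell s$ bad triples. A random $h$-element subset contains at most $\ell s(h/s)^3<1$ bad triples in expectation. A subset containing none projects to a strong immersion of $K_h$, and hence of $H$, so we answer yes.

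Suppose that it does not. The graph $H$ has a strong immersion in $G$ if and only if we can assign distinct cliques to the vertices of $H$ so that $G'$ has $\ell$ disjoint paths with the following properties. The $i$-th path joins the vertices of color $i$ in the cliques assigned to the ends of the $i$-th edge, and no path contains any other vertex of the assigned cliques.

This is a sentence of disjoint-paths logic. It quantifies over the $h\ell$ vertices of these cliques, and blocks those that are not endpoints by one-vertex paths. We evaluate it by the algorithm of [16]. □

## References

[1] D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, and S. Wiederrecht. Optimal bounds for the $k$-disjoint paths problem. arXiv:2605.14902, 2026.

[2] E. W. Chambers, J. Erickson, and A. Nayyeri. Homology flows, cohomology cuts. *SIAM J. Comput.* 41, 2012.

[3] K. Cho, E. Oh, and S. Wiederrecht. Linear-time FPT algorithm for surface disjoint paths via surface cutting. arXiv:2609.29324, 2026.

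[4] M. Cygan, D. Marx, M. Pilipczuk, and M. Pilipczuk. The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. In *FOCS*, 2013.

[5] G. Ding, A. Schrijver, and P. D. Seymour. Disjoint paths in a planar graph: a general theorem. *SIAM J. Discrete Math.* 5, 1992.

[6] S. Fortune, J. Hopcroft, and J. Wyllie. The directed subgraph homeomorphism problem. *Theoret. Comput. Sci.* 10, 1980.

[7] J. Geelen, T. Huynh, and R. B. Richter. Explicit bounds for graph minors. *J. Combin. Theory Ser. B* 132, 2018.

[8] M. Grohe, K. Kawarabayashi, D. Marx, and P. Wollan. Finding topological subgraphs is fixed-parameter tractable. In *STOC*, 2011. arXiv:1011.1827.

[9] G. Higman. Ordering by divisibility in abstract algebras. *Proc. London Math. Soc.* (3) 2, 1952.

[10] P. Jeavons, D. Cohen, and M. C. Cooper. Constraints, consistency and closure. *Artificial Intelligence* 101, 1998.

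[11] S. Khuller, J. Naor, and P. Klein. The lattice structure of flow in planar graphs. *SIAM J. Discrete Math.* 6, 1993.

[12] T. Korhonen, M. Pilipczuk, and G. Stamoulis. Minor containment and disjoint paths in almost-linear time. In *FOCS*, 2024.

[13] D. Marx and A. Sidiropoulos. The limited blessing of low dimensionality: when $1-1/d$ is the best possible exponent for $d$-dimensional geometric problems. In *SoCG*, 2014.

[14] B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. *SIAM J. Discrete Math.* 12, 1999.

[15] N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.

[16] N. Schirrmacher, S. Siebertz, G. Stamoulis, D. M. Thilikos, and A. Vigny. Model checking disjoint-paths logic on topological-minor-free graph classes. In *LICS*, 2024.

[17] A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. *SIAM J. Comput.* 23, 1994.

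[18] D. M. Thilikos and S. Wiederrecht. Killing a vortex. *J. ACM* 71, 2024.
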